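# Finiteness of factor analysis models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Drton, Sturmfels and Sullivant asked whether the factor analysis model with $m$ factors, and its vanishing ideal, are determined by principal submatrices whose size depends only on $m$. We prove both statements for every $m$. For the model, the optimal size is exactly $\lfloor (m+3)^2/4\rfloor$. This disproves, for every $m\ge3$, the value $2m+2$ conjectured by Drton and Xiao. For the ideal, we prove a more general conjecture of Draisma, Eggermont, Farooq and Meier over every Noetherian ring containing $\mathbb Q$. We also show that their conjecture fails over every other nonzero Noetherian ring.

## 1. Introduction

The factor analysis model with $p$ observed variables and $m$ factors is
$$F_{p,m}=\{\Omega+\Lambda\Lambda^{\top}:\ \Omega\text{ diagonal and positive definite},\ \Lambda\in\mathbb R^{p\times m}\}.$$
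Let $I_{p,m}\subseteq\mathbb R[\sigma_{ij}:i\le j]$ be its vanishing ideal. The finiteness problem of Drton, Sturmfels and Sullivant [DSS] asks, for fixed $m$:

* Is membership in $F_{p,m}$ decided by principal submatrices of bounded size?
* Is $I_{p,m}$ generated by the equations of principal submatrices of bounded size?

### Previous results

*The model.* It is shown in [DSS] that size $2m+2$ suffices under a nonvanishing hypothesis on minors. Drton and Xiao [DX] removed this hypothesis for $m\le2$. They showed that no smaller size works for any $m$, and conjectured that $2m+2$ is the right size in general. Draisma [D1] proved set-theoretic finiteness for the Zariski closure of $F_{p,m}$, without an explicit bound. To my knowledge, no bound was known for the model itself when $m\ge3$.

*The ideal.* Finiteness holds for $m=1$ (see [DSS]) and, by Brouwer and Draisma [BD], for $m=2$. The general case is recorded as open in [DEFM, Example 1.2.1].

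The ideal problem belongs to a wider conjecture. An *FI-algebra* over a ring $K$ is a functor $A$ from finite sets with injections to commutative $K$-algebras. Ideals, subalgebras and modules must be compatible with all injections. Thus "finitely generated" means finitely generated up to relabelling indices. An FI-algebra is *Noetherian* if all its ideals are finitely generated. We say that $A$ has *width one* if it is generated by finitely many elements of $A(\emptyset)$ and $A(\{1\})$.

**Conjecture** [DEFM, Conjecture 1.1.3]. *Let $K$ be Noetherian and let $\varphi:B\to A$ be a morphism of FI-algebras over $K$, where $B$ is finitely generated and $A$ has width one. Then $\ker\varphi$ is finitely generated.*

This is known for monomial maps [DEKL], and up to radical [DEFM]. The closing remark of Ganapathy [G] describes, in effect, a counterexample in characteristic 2 with a nonreduced target.

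### New results

Put $h(m)=\lfloor (m+3)^2/4\rfloor$. Its first values are $2,4,6,9,12,16$.

**Theorem 1.** *Let $m\ge0$ and $p\ge h(m)$. A positive definite $p\times p$ matrix lies in $F_{p,m}$ if and only if all its principal submatrices of size $h(m)$ lie in $F_{h(m),m}$. For every such $m$ and $p$, this is false with $h(m)-1$ in place of $h(m)$.*

**Theorem 2.** *For every $m$ there is $p_0$ such that, for all $p\ge p_0$, the ideal $I_{p,m}$ is generated by the copies of $I_{p_0,m}$ on the principal submatrices of size $p_0$.*

*Moreover, for each $i$, the minimal $i$-th syzygies of $I_{p,m}$ have degrees bounded independently of $p$. Each graded Betti number is eventually a polynomial in $p$.*

**Theorem 3.** *Let $K$ be a nonzero Noetherian ring.*

1. *If $\mathbb Q\subseteq K$, the Conjecture holds over $K$. Moreover, every finitely generated module over the image of $\varphi$ is Noetherian.*
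2. *Otherwise the Conjecture fails over $K$. Over any field of positive characteristic, it fails even when all $A(S)$ and $B(S)$ are polynomial rings.*

As observed in [AKS, Section 3], Theorem 3(1) also implies ideal-theoretic finiteness for all moment varieties of mixtures of product distributions. Our proof of Theorem 2 does not give an explicit value of $p_0$.

### Method

Anderson and Rubin [AR] determine a diagonal entry of $\Lambda\Lambda^\top$ by bordering a nonzero off-diagonal $m\times m$ minor. The matching criterion of Sturma, Kranzlmüller, Portakal and Drton [SKPD] applies this argument *locally*. It works with groups of variables whose rank may be less than $m$, selects the minors by matchings, and proceeds recursively. They use this to prove generic identifiability of sparse models.

We use the same idea for finiteness. In Section 2, a local Anderson–Rubin inequality, valid without genericity, measures the cost in rank of changing diagonal entries. A recursion on rank then gives Theorem 1. In Section 3, we find a matching inside a monomial and use the corresponding minor to rewrite the monomial. This continues until its indices split into boundedly many blocks, where invariant theory applies.

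## 2. The model: proof of Theorem 1

For a real symmetric matrix $M$ indexed by $V$ and a set $S\subseteq V$, let $M[S]$ be the principal submatrix on $S$. Let $\rho_M(S)$ be the dimension of the span of the rows of $M$ indexed by $S$. The function $\rho_M$ is submodular.

### 2.1. A local Anderson–Rubin inequality

**Lemma 4.** *Let $T\subseteq V$ and $c=\operatorname{rank}M-\rho_M(V\setminus T)$.*

*(a) If $P$ is symmetric, vanishes outside $T\times T$, and $P[T]$ is invertible, then*
$$\operatorname{rank}(M+P)\ge\operatorname{rank}M+|T|-2c.$$

*(b) If $v\in T$ and $D$ is a diagonal matrix on $V\setminus v$ with support exactly $T\setminus v$, then*
$$\operatorname{rank}(M[V\setminus v]+D)\ge\operatorname{rank}M+|T|-2c-1.$$

*Proof.* (a) The vectors in the column space of $M$ that vanish outside $T$ form a space $C$ of dimension $c$. If $x\in\ker(M+P)$, then $Px=-Mx\in C$. The kernel of the resulting map $\ker(M+P)\to C$ consists of the vectors with $x_T=0$ and $Mx=0$. By symmetry of $M$, it has dimension $|V\setminus T|-\rho_M(V\setminus T)$. Therefore
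$$\dim\ker(M+P)\le c+|V|-|T|-(\operatorname{rank}M-c),$$
which is the claim.

(b) Add a zero row and column to $M$, indexed by $*$, and extend $D$ by zeros. Apply (a) to the set $T\cup\{*\}$ and the matrix $P=D+e_ve_*^\top+e_*e_v^\top$. The value of $c$ is unchanged. In $M+P$, row and column $*$ can be used to clear column and row $v$. Hence $\operatorname{rank}(M+P)=\operatorname{rank}(M[V\setminus v]+D)+2$. ∎

### 2.2. The upper bound

A *completion* of $\Sigma=(\sigma_{uv})$ is a real symmetric matrix $N$ with the same off-diagonal entries as $\Sigma$. Call it *admissible* if it is positive semidefinite, has rank at most $m$, and satisfies $N_{vv}<\sigma_{vv}$ for all $v$. A matrix is in the model exactly when it has an admissible completion. This property passes to principal submatrices.

Let $\Sigma$, indexed by a set $V$ of size $p$, be a minimal obstruction. This means that $\Sigma$ has no admissible completion, while each $\Sigma[V\setminus v]$ has one, which we call $N^v$. We must show that $p\le h(m)$. Since $h(m)\ge2m+2$, we may assume $p\ge2m+3$.

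**Step 1: choose a dense set of variables.** Let $n$ be the least rank of any completion of $\Sigma$, with no positivity condition. Extending some $N^u$ by one row and column shows that $n\le m+2$. Fix a completion $M$ of rank $n$. If $n=m+2$, choose $M$ to be such an extension of $N^u$.

Write $\rho=\rho_M$. As in the theory of matroid union, consider
$$f(S)=|S|-2\rho(S).$$
If $n\le m+1$, then $f(V)>0$. If $n=m+2$, then $\rho(V\setminus u)\le m+1$, so $f(V\setminus u)\ge0$. Since $f(\emptyset)=0$, in both cases $f$ has a nonempty maximizer $W$.

For $T\subseteq W$ put
$$g(T)=f(W)-f(W\setminus T)=|T|-2\bigl(\rho(W)-\rho(W\setminus T)\bigr).$$
The function $g$ is nonnegative and submodular. Consequently
$$g(T\cup T')\le g(T)+g(T'). \tag{1}$$
Also
$$p-2n=f(V)\le f(W)=g(W). \tag{2}$$

For $v\in W$ define
$$T_v=\{v\}\cup\{u\in W\setminus v:\ N^v_{uu}\ne M_{uu}\}.$$

**Step 2: we have $g(T_v)\le m+1-n$.** Let $M'$ be the completion of $\Sigma$ whose diagonal agrees with $M$ on $W$ and with $N^v$ outside $W$. Then $\operatorname{rank}M'\ge n$ by minimality of $n$. The rows of $M'$ indexed by $W$ are those of $M$. Submodularity therefore gives
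$$\operatorname{rank}M'-\rho_{M'}(V\setminus T_v)\le\rho(W)-\rho(W\setminus T_v).$$
The matrix $N^v-M'[V\setminus v]$ is diagonal with support exactly $T_v\setminus v$. Lemma 4(b) now gives $m\ge\operatorname{rank}N^v\ge n+g(T_v)-1$, as claimed. In particular $m+1-n\ge0$.

**Step 3: an independence property.** Let $Z=\{v\in W:M_{vv}\ge\sigma_{vv}\}$. Since $N^v$ is admissible, $Z\subseteq T_v$ for every $v\in W$. We claim:

> If $v\in W\setminus Z$, then row $v$ of $M$ is not in the span of the rows indexed by $W\setminus T_v$.

Suppose it is. Extend $N^v$ to a completion $N$ of $\Sigma$ by setting $N_{vv}=M_{vv}$. The rows of $N$ indexed by $\{v\}\cup(W\setminus T_v)$ equal those of $M$. So row $v$ of $N$ is a linear combination of its other rows. By symmetry, $N$ is congruent to $N^v\oplus(0)$. Thus $N$ is positive semidefinite of rank at most $m$. As $v\notin Z$, it is admissible, a contradiction.

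**Step 4: $W$ is a union of at most $\max(1,n)$ of the sets $T_v$.** If $Z=W$, any one $T_v$ equals $W$. Otherwise put $U_0=\emptyset$ and choose $v_1\in W\setminus Z$. Set $U_j=T_{v_1}\cup\dots\cup T_{v_j}$, and choose $v_{j+1}\in W\setminus U_j$ as long as this is possible.

Since $Z\subseteq U_1$, no $v_j$ lies in $Z$. We have $v_j\in W\setminus U_{j-1}$ and $W\setminus U_j\subseteq W\setminus T_{v_j}$. So Step 3 gives
$$\rho(W\setminus U_j)<\rho(W\setminus U_{j-1}).$$
The process therefore stops after at most $\rho(W)\le n$ steps.

Combining (1), (2) and Steps 2 and 4 gives
$$p\le 2n+\max(1,n)\,(m+1-n).$$
For $n=0$ the right side is $m+1$. For $n\ge1$ it is $n(m+3-n)$. Both are at most $h(m)$. ∎

### 2.3. The lower bound

We construct a positive definite minimal obstruction of size $h(m)$. Its direct sum with an identity matrix then proves the last assertion of Theorem 1 for every $p\ge h(m)$.

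For $m=0$, take any nondiagonal positive definite $2\times2$ matrix. For $m\ge1$, choose integers $a,b\ge2$ with $a+b=m+3$ and $ab=h(m)$.

Let $Q$ be the $a\times a$ matrix with diagonal entries $1$ and off-diagonal entries $-\theta$, where $\theta=2/(2a-3)$. A principal submatrix of size $k$ has eigenvalues $1+\theta$, with multiplicity $k-1$, and $1-(k-1)\theta$. Hence $\det Q<0$, while the principal submatrix $Q'$ of size $a-1$ is positive definite. Put $\delta=-\det Q/\det Q'>0$.

Let $V$ consist of $a$ blocks of size $b$. Set $M_{uv}=Q_{ij}$ when $u$ is in block $i$ and $v$ is in block $j$. Then $M$ has rank $a$. Let $\Sigma=M+LI$, where $L>\delta(b-1)$ is large enough to make $\Sigma$ positive definite.

*The matrix $\Sigma$ is not in the model.* Let $N$ be a positive semidefinite completion, and let $T$ be the support of the diagonal matrix $N-M$. Since $Q$ is invertible, the number $c$ in Lemma 4 is the number of blocks contained in $T$. If $c=0$, then $Q$ is a principal submatrix of $N$, which is impossible. So $c\ge1$, and Lemma 4(a) gives
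$$\operatorname{rank}N\ge a+c(b-2)\ge a+b-2=m+1.$$

*Each $\Sigma[V\setminus v]$ is in the model.* Obtain $N$ from $M[V\setminus v]$ by adding $\delta(b-1)$ to the $b-1$ remaining diagonal entries in the block of $v$. Then $\Sigma[V\setminus v]-N$ is diagonal and positive definite.

Within each of the other blocks the rows of $N$ coincide. Eliminate the repeated rows and columns, and take the Schur complement of $Q'$. This shows that $N$ is congruent to
$$0\ \oplus\ Q'\ \oplus\ \delta\bigl((b-1)I_{b-1}-\mathbf 1\mathbf 1^\top\bigr).$$
This matrix is positive semidefinite of rank $(a-1)+(b-2)=m$. ∎

For $m=3$, an explicit example has three blocks of size three. Its entries are $14$ on the diagonal, $3$ elsewhere within blocks, and $-2$ between blocks. It is not in $F_{9,3}$, although all its principal $8\times8$ submatrices are in $F_{8,3}$.

## 3. Noetherianity modulo off-diagonal minors

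In this section $K$ is a Noetherian ring containing $\mathbb Q$, and $\mathbb N$ includes $0$.

Fix a finite set $\mathcal T$ of *types*. Each type $\tau$ has an arity $d_\tau\ge0$. Let $d\ge1$ be an upper bound for the arities. Define an FI-algebra $R$ by
$$R(S)=K\bigl[y^\tau_{i_1\dots i_{d_\tau}}:\ \tau\in\mathcal T,\ i_1,\dots,i_{d_\tau}\in S\text{ distinct}\bigr].$$
Every finitely generated FI-algebra is a quotient of such an $R$.

Fix $r\ge1$. Choose a type $\tau$ and one of its index positions. Choose $r+1$ ways to fill the other positions, and $r+1$ indices occurring in none of these fillings. Inserting each of these indices into each filling gives an $(r+1)\times(r+1)$ matrix of variables. Following [DEFM], we call its determinant an *off-diagonal minor*.

Let $J$ be the ideal generated by all these minors. It is finitely generated, since each minor involves at most $d(r+1)$ indices.

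**Theorem 5.** *The FI-algebra $R/J$ is Noetherian.*

We use the following known results.

* **Cohen's theorem.** Every width-one FI-algebra over a Noetherian ring is Noetherian. See [C, AH, HS], and [DEFM, Section 3] for this formulation.
* **Invariant theory over $\mathbb Q$** [GW]. Rational representations of products of general linear groups are completely reducible. In particular, there is a Reynolds projection from a ring onto its invariant ring, linear over the invariants. The $\mathrm{GL}_r$-invariants of vectors and covectors are generated by their pairings.
* **The Cauchy formula over $\mathbb Q$** [W]. We have $\operatorname{Sym}(U\otimes U')=\bigoplus_\lambda \mathbf S_\lambda U\otimes \mathbf S_\lambda U'$. The ideal of $(r+1)$-minors is the sum of the terms in which $\lambda$ has more than $r$ rows.

### 3.1. The coloured case

Fix a finite set of colours. For a coloured finite set $S$, let $P(S)\subseteq R(S)$ be the polynomial ring in those variables whose indices have pairwise distinct colours.

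The variables with a given type and a given sequence of distinct colours form a tensor with no missing entries. A *flattening* of this tensor is the matrix whose columns are indexed by one position and whose rows are indexed by all the others. Let $H(S)\subseteq P(S)$ be generated by the $(r+1)$-minors of all flattenings of all these tensors. These minors are off-diagonal, so $H(S)\subseteq J(S)$.

**Lemma 6.** *Let $S_1,S_2,\dots$ be coloured finite sets, and let $g_\nu\in P(S_\nu)$. For some $\nu$, the element $g_\nu$ lies in the ideal of $P(S_\nu)$ generated by $H(S_\nu)$ and the elements $\pi(g_\mu)$, where $\mu<\nu$ and $\pi:S_\mu\to S_\nu$ is a colour-preserving injection.*

The use of a Reynolds projection below is Kuttler's device; see [D2]. The kernel computation is the known description of the ideal of a subspace variety [LW]. We include its short proof.

*Proof.* First work over $\mathbb Q$ with a single tensor $(y_{i_1\dots i_k})$, where $i_a$ ranges over a finite set $X_a$. Let $P_0$ be its polynomial ring and $H_0$ its ideal of minors. Define
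$$\vartheta(y_{i_1\dots i_k})=\sum_{h_1,\dots,h_k=1}^r\gamma_{h_1\dots h_k}\,x^{(1)}_{i_1h_1}\cdots x^{(k)}_{i_kh_k}\ \in\ C_0:=\mathbb Q[\gamma,x].$$
The group $G=(\mathrm{GL}_r)^k$ acts on $C_0$. Its $a$-th factor acts on the second index of $x^{(a)}$ and dually on the $a$-th index of $\gamma$.

*The image of $\vartheta$ is $C_0^G$.* The invariants of the first factor are generated by $x^{(2)},\dots,x^{(k)}$ and the pairings $\sum_{h_1}x^{(1)}_{i_1h_1}\gamma_{h_1\dots h_k}$. They form an equivariant quotient of the polynomial ring on these generators. Taking invariants preserves surjections, by complete reducibility. So we may repeat the argument for each remaining factor, which leaves exactly the generators $\vartheta(y_{i_1\dots i_k})$.

*The kernel of $\vartheta$ is $H_0$.* Each flattening of $\vartheta(y)$ factors through a free module of rank $r$, so $H_0\subseteq\ker\vartheta$. If the inclusion were strict, $\ker\vartheta/H_0$ would contain a nonzero highest weight vector for $\prod_a\mathrm{GL}(\mathbb Q^{X_a})$. Apply the Cauchy formula to each flattening. It shows that the weight of this vector is supported on at most $r$ elements of each $X_a$. The vector is therefore represented by a polynomial in a subtensor with all sides of length at most $r$. But $\vartheta$ is injective on such polynomials: specialize the relevant rows of each $x^{(a)}$ to distinct standard basis vectors. This is a contradiction.

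Thus $P_0/H_0$ is a subring of $C_0$, and a direct summand as a $P_0/H_0$-module. Take the tensor product over all types and colour sequences, using separate variables $\gamma,x$ for each, and extend scalars to $K$. We obtain an embedding
$$P(S)/H(S)\hookrightarrow C(S)$$
that commutes with colour-preserving injections and has a $P(S)/H(S)$-linear retraction. Here $C(S)$ is a polynomial ring. Its variables are finitely many $\gamma$'s and, for each $i\in S$, a finite list of $x$'s determined by the colour of $i$.

Let $D_\kappa$ be the polynomial ring over $K$ on the list for colour $\kappa$. The FI-algebra
$$\widetilde C(S)=K[\gamma]\otimes\Bigl(\prod_\kappa D_\kappa\Bigr)^{\otimes S}$$
has width one. The ring $\widetilde C(S)$ is the product of the rings $C(S)$ over all colourings of $S$.

Place the image of $g_\nu$ in the factor for the given colouring of $S_\nu$, with zero in all other factors. By Cohen's theorem, one of these elements lies in the ideal generated by its predecessors. Project this relation to the factor for the given colouring. Injections that do not preserve colours contribute zero. Applying the retraction proves the lemma. ∎

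### 3.2. Profiles

Different monomials of one polynomial may need different colourings, so Lemma 6 does not apply directly to $R$. We introduce a notion of leading part which determines its own colouring.

For a monomial $u\in R([n])$ and $i\ne j$, let $\epsilon_{ij}(u)$ count the variables of $u$, with multiplicity, whose indices include both $i$ and $j$. Define the *profile* $\operatorname{prof}(u)=(a_1,\dots,a_n)\in\mathbb N^n$ recursively by
$$a_j=\sum_{c<i<j}\epsilon_{ij}(u),$$
where $c$ is the largest index less than $j$ with $a_c>0$, and $c=0$ if there is none.

Informally, we scan the indices from left to right and add them to a block. We close the block when the next index shares a variable with one of its members.

We compare vectors lexicographically. This is a well-order on $\mathbb N^n$.

Given a profile $a$, call the positions $c_1<\dots<c_s$ of its nonzero entries the *cuts*. Put $c_0=0$ and $c_{s+1}=n+1$, and define the *blocks*
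$$B_t=\{i:c_{t-1}<i<c_t\}\qquad(1\le t\le s+1).$$
The classes $B_1,\{c_1\},\dots,B_s,\{c_s\},B_{s+1}$ colour $[n]$ with $2s+1$ colours. For any monomial $u\in R([n])$ define its *weight* with respect to $a$ by
$$w_a(u)=(b_1,e_1,\dots,b_s,e_s,b_{s+1}),$$
where
$$b_t=\sum_{\substack{i,j\in B_t\\ i<j}}\epsilon_{ij}(u),\qquad e_t=\sum_{i\in B_t}\epsilon_{ic_t}(u).$$
Unlike the profile, the weight is additive under multiplication of monomials. It also depends only on the colours of the indices in each variable. Put
$$\bar a=(0,a_{c_1},0,a_{c_2},\dots,0,a_{c_s},0).$$

**Lemma 7.** *The profile of a monomial $u$ is less than, equal to, or greater than $a$ according as $w_a(u)$ is less than, equal to, or greater than $\bar a$.*

*Proof.* Let $a'=\operatorname{prof}(u)$. Suppose $a'$ and $a$ agree before position $j$, and that $j\in B_t$ or $j=c_t$. Then
$$a'_j=\sum_{i\in B_t,\ i<j}\epsilon_{ij}(u).$$
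If $a'=a$, this gives $w_a(u)=\bar a$.

Otherwise let $j$ be the first position where $a'$ and $a$ differ, with $t$ as above. The first $2(t-1)$ entries of $w_a(u)$ and $\bar a$ agree. If $j\in B_t$, then $a'_j>0=a_j$ and $b_t>0$, so both comparisons give "greater". If $j=c_t$, then $b_t=0$ and $e_t=a'_j$, so both are decided by comparing $a'_j$ with $a_j$. ∎

### 3.3. Rewriting along a matching

**Lemma 8.** *If the profile of a monomial $u$ has more than $2d^2|\mathcal T|\,r$ cuts, then $u$ is congruent modulo $J$ to a linear combination of monomials of smaller profile.*

*Proof.* Use the cuts and blocks of $\operatorname{prof}(u)$, and put $E_t=B_t\cup\{c_t\}$ for $1\le t\le s$. For each $t$ choose a variable $Y_t$ dividing $u$ whose indices include $c_t$ and an element of $B_t$.

Draw an arrow $t\to t'$ if $t\ne t'$ and $Y_t$ has an index in $E_{t'}$. All outdegrees are less than $d$. So every nonempty subgraph of the underlying undirected graph has a vertex of degree less than $2d$. By greedy colouring, the graph splits into at most $2d$ independent sets.

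By the pigeonhole principle, there are $t_0<\dots<t_r$ such that:

1. the variables $Y_{t_k}$ all have the same type, and $c_{t_k}$ occupies the same position in $Y_{t_k}$ for every $k$;
2. $Y_{t_k}$ has no index in $E_{t_l}$ when $l\ne k$.

Let $Y_{kl}$ be obtained from $Y_{t_k}$ by replacing $c_{t_k}$ with $c_{t_l}$. By the two properties, $\det(Y_{kl})$ is an off-diagonal minor. The variables $Y_{kk}=Y_{t_k}$ are distinct, so their product divides $u$. For a permutation $\pi$ of $\{0,\dots,r\}$ put
$$u_\pi=\frac{u}{\prod_kY_{kk}}\prod_kY_{k,\pi(k)}.$$
Then $u_{\mathrm{id}}=u$ and $\sum_\pi\operatorname{sgn}(\pi)\,u_\pi\in J([n])$.

Let $\pi\ne\mathrm{id}$, and let $k$ be the least index that $\pi$ moves. In passing from $u$ to $u_\pi$, only indices that are at least $c_{t_k}$ are moved between variables. So $\epsilon_{ij}$ is unchanged for $i,j<c_{t_k}$, and the two profiles agree before position $c_{t_k}$.

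At that position, each profile counts the variables containing $c_{t_k}$ together with an element of $B_{t_k}$, once for each such element. The index $c_{t_k}$ has left $Y_{t_k}$, which contributed at least $1$. It has entered a variable with no index in $B_{t_k}$, by property 2. No other contribution changes. Hence $\operatorname{prof}(u_\pi)<\operatorname{prof}(u)$. ∎

### 3.4. Proof of Theorem 5

The *leading profile* of a nonzero $f\in R([n])$ is the largest profile of its monomials. The *leading part* of $f$ is the sum of its terms with that profile.

Suppose that an ideal $I\supseteq J$ is not finitely generated. We construct $f_1,f_2,\dots$ recursively. Let $I_{\nu-1}$ be generated by $J,f_1,\dots,f_{\nu-1}$. Choose $n_\nu$ with $I([n_\nu])\ne I_{\nu-1}([n_\nu])$. Then choose
$$f_\nu\in I([n_\nu])\setminus I_{\nu-1}([n_\nu])$$
with the least possible leading profile $a^\nu$. Let $g_\nu$ be its leading part.

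The profile $a^\nu$ has at most $2d^2|\mathcal T|r$ cuts. Otherwise we could apply Lemma 8 to every monomial of $g_\nu$. This would change $f_\nu$ by an element of $J$ and lower its leading profile.

Hence infinitely many $a^\nu$ have the same number $s$ of cuts. Consider only these $\nu$, and give $[n_\nu]$ the colouring with $2s+1$ colours determined by $a^\nu$. By Lemma 7, all monomials of $g_\nu$ have weight $\bar a^\nu$, and all monomials of $f_\nu-g_\nu$ have smaller weight. In particular every $b_t$ vanishes on the monomials of $g_\nu$. So no variable in $g_\nu$ has two indices of the same colour, and $g_\nu\in P([n_\nu])$.

By Lemma 6, for some $\nu$ we have
$$g_\nu=\eta+\sum_k z_k\,\pi_k(g_{\mu_k}). \tag{3}$$
Here $\eta\in H([n_\nu])$, each $\mu_k<\nu$, each $\pi_k$ is a colour-preserving injection, and each $z_k$ is a scalar multiple of a monomial.

Grade $R([n_\nu])$ by the weight $w_{a^\nu}$. The ideal $H([n_\nu])$ is homogeneous, since all entries of one coloured tensor have the same weight. Colour-preserving injections preserve weights, so each summand $z_k\pi_k(g_{\mu_k})$ is homogeneous too. Taking a homogeneous component of (3), we may assume that $\eta$ and all these summands have weight $\bar a^\nu$.

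Now consider
$$f'=f_\nu-\eta-\sum_kz_k\,\pi_k(f_{\mu_k}).$$
It is congruent to $f_\nu$ modulo $I_{\nu-1}$, so it lies in $I([n_\nu])\setminus I_{\nu-1}([n_\nu])$. By (3),
$$f'=(f_\nu-g_\nu)-\sum_kz_k\,\pi_k(f_{\mu_k}-g_{\mu_k}).$$
Weights are additive, and the lexicographic order is invariant under translation. So every monomial of $f'$ has weight less than $\bar a^\nu$. By Lemma 7, the leading profile of $f'$ is less than $a^\nu$. This contradicts the choice of $f_\nu$. ∎

## 4. Proofs of Theorems 3(1) and 2

*Proof of Theorem 3(1).* Choose a surjection $R\to B$ with $R$ as in Section 3, and let $\psi:R\to A$ be its composite with $\varphi$. As in [DEFM], $\psi$ kills all sufficiently large off-diagonal minors. Indeed, since $A$ has width one, there is an $r\ge1$ such that, for every type $\tau$,
$$\psi(y^\tau_{i_1\dots i_{d_\tau}})=\sum_{h=1}^r\alpha^\tau_{h0}\,\alpha^\tau_{h1}(i_1)\cdots\alpha^\tau_{hd_\tau}(i_{d_\tau}).$$
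Here $\alpha^\tau_{h0}$ comes from $A(\emptyset)$, and $\alpha^\tau_{hk}(i)$ is the image of a fixed element of $A(\{1\})$ under $1\mapsto i$. Thus the image of each matrix defining $J$ factors through a free module of rank $r$. Its determinant vanishes, so $J\subseteq\ker\psi$.

By Theorem 5 and the finite generation of $J$, the ideal $\ker\psi$ is finitely generated. So is its image $\ker\varphi$ in $B$.

Let $\mathcal M$ be a finitely generated module over $A'=\operatorname{im}\varphi$. Form the FI-algebra $A'\oplus\mathcal M$ with $\mathcal M^2=0$. It is a quotient of an algebra $R'$ obtained from $R$ by adding one type for each generator of $\mathcal M$. The off-diagonal minors of the new types have degree $r+1\ge2$, so they also map to zero. By Theorem 5, $A'\oplus\mathcal M$ is Noetherian. Submodules of $\mathcal M$ are ideals of this algebra, and hence are finitely generated. ∎

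*Proof of Theorem 2.* Take $K=\mathbb R$, and let $B(S)=\mathbb R[\sigma_{ij}:i,j\in S]$ with $\sigma_{ij}=\sigma_{ji}$. Let $A(S)=\mathbb R[\omega_i,\lambda_{ih}:i\in S,\ h\in[m]]$, and define
$$\varphi(\sigma_{ij})=\delta_{ij}\,\omega_i+\sum_{h=1}^m\lambda_{ih}\lambda_{jh}.$$
The parameter region $\omega_i>0$ is Zariski dense, so $(\ker\varphi)([p])=I_{p,m}$. By Theorem 3(1), this kernel is generated by finitely many elements, all defined on sets of size at most some $p_0$. For $p\ge p_0$, every injection of such a set into $[p]$ factors through a set of size $p_0$. This proves the first assertion.

Put $A'=\operatorname{im}\varphi$, and let $L(S)$ be the span of the variables of $B(S)$. The graded space $\operatorname{Tor}^{B(S)}_i(A'(S),\mathbb R)$ is the $i$-th homology of the Koszul complex $A'(S)\otimes\bigwedge^\bullet L(S)$. Each term of this complex is a finitely generated $A'$-module. By Theorem 3(1), so is each homology module.

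The variables act as zero on Koszul homology. Hence $\operatorname{Tor}_i$ is a finitely generated FI-module over $\mathbb R$. It is therefore concentrated in finitely many degrees, independently of $S$. Finally, the dimension of a finitely generated FI-module over a field is eventually polynomial in $|S|$ [CEFN, Theorem B]. Apply this in each degree. ∎

## 5. Positive characteristic: proof of Theorem 3(2)

If $\mathbb Q\not\subseteq K$, some prime number $\ell$ is not a unit of $K$. Then $K$ has a residue field $\Bbbk$ of characteristic $\ell$. A counterexample over $\Bbbk$ is also one over $K$, so we work over an arbitrary field $\Bbbk$ of characteristic $\ell$.

We use the idea of summing the coefficients of Hamiltonian cycles. It comes from the characteristic 2 argument of Draisma, Krasilnikov and Krone, as presented in [G].

Let $A(S)=\Bbbk[x_{ih}:i\in S,\ h\in[\ell]]$. Put $t_i=x_{i1}^2$. Let $q_i^\alpha$ run through the forms
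$$x_{ih}x_{ih'}\quad(h<h'),\qquad x_{ih}^2-x_{i1}^2\quad(h>1).$$
Together with $t_i$, these are a basis of the quadratic forms in $x_{i1},\dots,x_{i\ell}$.

Let $B(S)$ be the polynomial ring in variables $y_{ij}=y_{ji}$, $z_i^\alpha$, $z_{ij}^\alpha$ and $z_{ijk}^\alpha$, where the indices of each variable are distinct. Define $\varphi:B\to A$ by
$$y_{ij}\mapsto\sum_hx_{ih}x_{jh},\qquad z^\alpha_i\mapsto q^\alpha_i,\qquad z^\alpha_{ij}\mapsto q^\alpha_it_j,\qquad z^\alpha_{ijk}\mapsto q^\alpha_ix_{j1}x_{k1}.$$
Grade $A(S)$ by $\mathbb N^S$, recording the degree at each index. Give each variable of $B(S)$ the degree of its image. Let $\mathfrak q\subseteq A$ be the ideal generated by the $q$'s, and $\mathfrak z\subseteq B$ the ideal generated by the $z$'s. Then $\varphi(\mathfrak z)\subseteq\mathfrak q$.

Regard monomials in the $y$'s as multigraphs. Modulo $\mathfrak q$ we have $x_{ih}x_{ih'}\equiv\delta_{hh'}t_i$. So for distinct $j_1,\dots,j_k$ with $k\ge2$,
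$$\varphi(y_{j_1j_2}\cdots y_{j_{k-1}j_k})\equiv t_{j_2}\cdots t_{j_{k-1}}\sum_hx_{j_1h}x_{j_kh}, \tag{4}$$
$$\varphi(y_{j_1j_2}\cdots y_{j_{k-1}j_k}y_{j_kj_1})\equiv\ell\,t_{j_1}\cdots t_{j_k}=0. \tag{5}$$
Fix $n\ge3$ and write $\mathbf 2=(2,\dots,2)\in\mathbb N^n$.

**Claim 1.** *Every element of $\mathfrak q([n])$ of degree $\mathbf 2$ lies in $\varphi(\mathfrak z)$.*

These elements are spanned by the products
$$\beta=\prod_{i\in U}q_i^{\alpha_i}\prod_{j\notin U}t_j\qquad(\emptyset\ne U\subseteq[n]).$$
We use induction on $k=n-|U|$. If $k\le1$, then $\beta$ is the image of a product of $z$'s. Otherwise write $[n]\setminus U=\{j_1,\dots,j_k\}$, choose $i\in U$, and consider
$$z^{\alpha_i}_{ij_1j_k}\;y_{j_1j_2}\cdots y_{j_{k-1}j_k}\prod_{i'\in U\setminus i}z^{\alpha_{i'}}_{i'}\ \in\ \mathfrak z.$$
Apply (4) in the ring $A([n]\setminus U)$. It shows that the image of this monomial is $\beta$ plus a combination of such products with strictly larger $U$. This proves the claim.

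By (5) and Claim 1, the kernel of $\varphi$ contains an element
$$\Phi_n=y_{12}y_{23}\cdots y_{n1}-\zeta_n,$$
where $\zeta_n\in\mathfrak z$ has degree $\mathbf 2$.

Define a linear functional $\chi$ on the degree $\mathbf 2$ part of $B([n])$. It takes the value $1$ on monomials in the $y$'s that form a single $n$-cycle, and $0$ on all other monomials. Then $\chi(\Phi_n)=1$.

**Claim 2.** *Let $v\in[n]$, let $f\in(\ker\varphi)([n]\setminus v)$ be homogeneous, and let $g$ be a monomial such that $fg$ has degree $\mathbf 2$. Then $\chi(fg)=0$.*

This is clear if $g\in\mathfrak z$. Otherwise $g$ has exactly two edges at $v$. In one of them replace $v$ by a new index $v'$, obtaining a monomial $g'$. Put
$$\xi=\Bigl(\sum_hx_{vh}x_{v'h}\Bigr)\prod_{i\in[n]\setminus v}t_i.$$
Our choice of basis for the quadratic forms shows that $\xi\notin\mathfrak q$.

For each monomial $u$ of $f$ we have
$$\varphi(ug')\equiv\chi(ug)\,\xi\pmod{\mathfrak q}.$$
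Indeed, both sides are zero if $u\in\mathfrak z$. Otherwise $ug$ is a disjoint union of cycles, and $ug'$ is obtained by opening one of them into a path from $v$ to $v'$. The congruence then follows from (4) and (5).

Summing over the terms of $f$ gives $0=\varphi(fg')\equiv\chi(fg)\,\xi$. This proves the claim.

If $\ker\varphi$ were finitely generated, then for large $n$ the ideal $(\ker\varphi)([n])$ would be generated by homogeneous elements that each omit some index. Claim 2 would give $\chi(\Phi_n)=0$, a contradiction. ∎

## References

[AH] M. Aschenbrenner, C. J. Hillar, *Finite generation of symmetric ideals*, Trans. Amer. Math. Soc. 359 (2007).

[AKS] Y. Alexandr, J. Kileel, B. Sturmfels, *Moment varieties for mixtures of products*, ISSAC 2023; arXiv:2301.09068.

[AR] T. W. Anderson, H. Rubin, *Statistical inference in factor analysis*, Proc. Third Berkeley Symposium, vol. 5 (1956).

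[BD] A. E. Brouwer, J. Draisma, *Equivariant Gröbner bases and the Gaussian two-factor model*, Math. Comp. 80 (2011).

[C] D. E. Cohen, *On the laws of a metabelian variety*, J. Algebra 5 (1967).

[CEFN] T. Church, J. S. Ellenberg, B. Farb, R. Nagpal, *FI-modules over Noetherian rings*, Geom. Topol. 18 (2014).

[D1] J. Draisma, *Finiteness for the k-factor model and chirality varieties*, Adv. Math. 223 (2010).

[D2] J. Draisma, *Noetherianity up to symmetry*, arXiv:1310.1705.

[DEFM] J. Draisma, R. H. Eggermont, A. Farooq, L. Meier, *Image closure of symmetric wide-matrix varieties*, arXiv:2212.12458.

[DEKL] J. Draisma, R. H. Eggermont, R. Krone, A. Leykin, *Noetherianity for infinite-dimensional toric varieties*, Algebra Number Theory 9 (2015).

[DSS] M. Drton, B. Sturmfels, S. Sullivant, *Algebraic factor analysis: tetrads, pentads and beyond*, Probab. Theory Related Fields 138 (2007).

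[DX] M. Drton, H. Xiao, *Finiteness of small factor analysis models*, arXiv:0908.1736.

[G] K. Ganapathy, *Non-noetherian GL-algebras in characteristic two*, arXiv:2408.04630.

[GW] R. Goodman, N. R. Wallach, *Symmetry, Representations, and Invariants*, Springer, 2009.

[HS] C. J. Hillar, S. Sullivant, *Finite Gröbner bases in infinite dimensional polynomial rings and applications*, Adv. Math. 229 (2012).

[LW] J. M. Landsberg, J. Weyman, *On the ideals and singularities of secant varieties of Segre varieties*, Bull. London Math. Soc. 39 (2007).

[SKPD] N. Sturma, M. Kranzlmüller, I. Portakal, M. Drton, *Matching criterion for identifiability in sparse factor analysis*, arXiv preprint, February 2025.

[W] J. Weyman, *Cohomology of Vector Bundles and Syzygies*, Cambridge University Press, 2003.
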